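\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\Avg}{Avg}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{subsection}

\title[Root Numbers in Geometric Families]{Root Number Equidistribution for Geometric Families over $\F_q(t)$}
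\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a fixed odd prime power. We determine when the root numbers in an algebraic family of symplectic Galois representations of $\F_q(t)$, such as a family of abelian varieties, equidistribute between $\pm1$ as the height grows. The rank and the number of parameters are arbitrary. We assume that the monodromy has order prime to $q$, that the discriminant is separable, and that $q$ is large in terms of the degree of the discriminant. In particular, $q$ may be prime. Equidistribution then holds under all local conditions if and only if some boundary divisor has odd conductor or a certain cycle of codimension two is nonzero. Otherwise the average root number is an Euler product. As special cases, half of the hyperelliptic curves of a given genus and half of the plane curves of a given degree have root number $-1$.

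The proof restricts the family to curves with a cusp, along which the root number is the quadratic character of a polynomial. The main new step is a local product decomposition of the corresponding Kummer sheaf on the hyperplane at infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Half of all elliptic curves $y^2=X^3+aX+b$ over $\Q$, ordered by height, are expected to have root number $-1$. Bhargava and Shankar \cite{BS13} prove this within a subfamily of density about $55\%$. The obstacle in the full family is that the root number is essentially $\mu(4a^3+27b^2)$ times a Jacobi symbol. Merikoski \cite{Mer25} obtains cancellation in the M\"obius factor under a conjecture on Hecke eigenvalues, and remarks that his method does not readily accommodate the symbol. This paper treats the problem over $\F_q(t)$, for families of every rank.

\subsubsection{Harmonic and Geometric Families}
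Sarnak, Shin and Templier \cite{SST16} distinguish harmonic families of $L$-functions, which are cut out by the trace formula, from geometric families, which come from a smooth proper scheme over an open subset of affine space. On the harmonic side, Dalal and Gerbelli-Gauthier \cite{DGG24} find a necessary and sufficient condition on the conductor for the root numbers of symplectic cusp forms on $\mathrm{GL}_N$ to equidistribute as the weight grows. They motivate their theorem by the question for elliptic curves and abelian varieties.

That question lies on the geometric side, where \cite[\S1]{SST16} points out that it leads to conjectures of Chowla type in several variables. For one-parameter families of elliptic curves over $\Q$, Helfgott \cite{Hel04} deduces from Chowla's conjecture and the squarefree sieve conjecture that a place of multiplicative reduction forces equidistribution.

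\subsubsection{Function Fields}
If the height is fixed and $q\to\infty$, the distribution of root numbers is a question about monodromy groups; see \cite{Kat05}. The analogue of the problem over $\Q$ is to fix $q$ and let the height grow. Here Conrad, Conrad and Helfgott \cite{CCH05} show that equidistribution can fail when the multiplicative locus is inseparable. Sawin and Shusterman \cite{SS22a,SS22b} prove Chowla's conjecture for a separable polynomial of degree $d$ in one variable when $q>4e^2d^2p^2$, where $p$ is the characteristic. Their method varies the argument by $p$th powers, and does not reach prime fields. Vanishing theorems of a different kind give related character sum estimates in \cite{ES26,Ma26}.

\subsection{Results}

\subsubsection{Setup}\label{sec setup}
Let $q$ be a power of an odd prime $p$, and put $A=\F_q[t]$ and $K=\F_q(t)$. Give the variables $x=(x_1,\dots,x_M)$ positive integer weights $w_1,\dots,w_M$. Let $F\in A[x]$ be primitive and squarefree over $\overline K$, of weighted degree $d\ge1$, and let $g\in A$ be nonzero. Put
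\[
X=\Spec A[1/g][x],\qquad \Delta=\{F=0\}\subset X,\qquad U=X\setminus\Delta .
\]

\begin{dfn}
A \emph{symplectic family} with discriminant $F$ is a lisse $\overline\Q_\ell$-sheaf $\mc F$ on $U$, with a perfect alternating pairing to $\overline\Q_\ell(1)$, such that the image of $\pi_1(U)$ has profinite order prime to $p$.
\end{dfn}

For example, let $f:Y\to U$ be smooth and projective, let $i$ be odd, and let $b$ be the $i$th Betti number of the fibers. If $p>b+1$ and $\ell$ is a primitive root modulo $p$, then $\mathrm{GL}_b(\Z_\ell)$ has order prime to $p$. By hard Lefschetz, $R^if_*\overline\Q_\ell(\frac{i+1}2)$ is then a symplectic family.

Each $x\in A^M$ with $F(x)\neq0$ gives a Galois representation $\mc F_x$ of $K$. Its \emph{root number} $\eps(x)=\prod_v\eps_v(x)=\pm1$ is the sign in the functional equation of its $L$-function. Put $\eps(x)=0$ if $F(x)=0$. We average over the boxes
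\[
B(n)=\{x\in A^M:\deg x_i\le w_in\},
\]
and allow local conditions. A \emph{cell} $\mc C$ is a choice of a ball $\mc C_v\subseteq\mc O_v^M$ for every place $v$ of $K$, equal to $\mc O_v^M$ for almost all $v$. Put
\[
\mc C(n)=\{x\in B(n): x\in\mc C_v\text{ for }v\ne\infty,\ (t^{-w_in}x_i)_i\in\mc C_\infty\}.
\]

Two invariants of $\mc F$ decide the answer. For an irreducible component $D$ of $\Delta$, the \emph{conductor} $a_D$ is the codimension of the inertia invariants at the generic point of $D$. We show in Proposition \ref{prop transversal} that there is a square class $h_D\in K(D)^\times/K(D)^{\times2}$ such that
\[
\eps_v(x)=(-1)^{a_D}\left(\frac{h_D(x)}{v}\right)
\]
whenever $x$ meets a general point of $D$ transversally at $v$. The \emph{residue} of $\mc F$ is
\[
\rho(\mc F)=\sum_D\dv(h_D)\pmod 2,
\]
a cycle of codimension two on $\A^M_K$. It is zero if $M=1$.

\subsubsection{Main Theorem}
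Put $q_0(d)=(6d+8)^{7000d^3}$.

\begin{thm}\label{mainthm}
Let $\mc F$ be a symplectic family whose discriminant has weighted degree $d$, and let $q\ge q_0(d)$. The following are equivalent:
\begin{enumerate}
\item For every cell $\mc C$,
\[
\lim_{n\to\infty}\frac1{|\mc C(n)|}\sum_{x\in\mc C(n)}\eps(x)=0.
\]
\item Some conductor $a_D$ is odd, or $\rho(\mc F)\neq0$.
\end{enumerate}
\end{thm}

The threshold $q_0(d)$ does not depend on $p$, on $M$, or on the rank of $\mc F$. When (2) fails, Theorem \ref{thm euler} computes the average as an Euler product, for every odd $q$.

\begin{note}
The residue cannot be left out of the criterion. Take the product of the Legendre curve with parameter $x_1$ and its quadratic twist by $x_2$. All three conductors equal $2$. We have $h_D=x_2$ on $x_1=0$ and on $x_1=1$, and $h_D=-1$ on $x_2=0$. Hence $\rho=(0,0)+(1,0)$.
\end{note}

\subsubsection{Limitations}
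We prove nothing over number fields, and we do not prove equidistribution for small $q$. Large $q$ is needed to overcome a Betti number that is exponential in $n$, and we have not tried to optimize $q_0(d)$. Our character sum estimate saves a power, but we use the squarefree sieve only qualitatively, so we obtain no rate of convergence.

\subsection{Application to Abelian Varieties and Hypersurfaces}

\begin{cor}\label{cor abelian}
Let $\mc A$ be an abelian scheme over $\{F\ne0\}\subset\A^M_K$, with $F$ as in \S\ref{sec setup}. Assume that $p>2\dim\mc A_x+1$, that $q\ge q_0(d)$, and that the reduction of $\mc A$ along some component of $F=0$ has odd toric rank. Then in every cell, half of the $\mc A_x$ have odd analytic rank. For each prime $\ell$, the same half have $\ell^\infty$-Selmer group of odd corank.
\end{cor}

\begin{cor}\label{cor examples}
In each of the following families over $\F_q(t)$, half of the members have root number $-1$ once $p$ is large enough in terms of the genus, or of the degree and dimension:
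\begin{itemize}
\item the hyperelliptic curves $y^2=X^{2h+1}+c_2X^{2h-1}+\dots+c_{2h+1}$ of genus $h\ge1$, ordered by $\max_i\deg(c_i)/2i$;
\item the smooth hypersurfaces of a given degree at least $3$ and a given odd dimension, including plane curves, ordered by the maximal degree of their coefficients.
\end{itemize}
\end{cor}

\subsection{Summary of Argument}
The model to keep in mind is $y^2=X^3+x_1X+x_2$, where $F=4x_1^3+27x_2^2$, $a_D=1$ and $h_D=6x_2$.

\noindent\underline{Step 1:}
When $F(x)$ is squarefree away from a finite set of places, the root number is a M\"obius function times a Jacobi symbol times finitely many locally constant factors (\S\ref{sec local}).

\noindent\underline{Step 2:}
We replace $x$ by $x+\gamma(ms)$, where $\gamma(y)$ is a polynomial curve, $m$ is a fixed modulus, and $s$ runs over the polynomials of degree at most $k\approx n/3$. Outside a small exceptional set, the root number becomes the quadratic character of a polynomial $R$ in the coefficients of $s$. This polynomial is a discriminant times a product of affine linear forms. We choose $\gamma(0)=\gamma'(0)=0$, so that almost every root of $F(x)$ is a simple branch point of the plane curve $F(x+\gamma(y))=0$ over the $t$-line (\S\ref{sec curves}).

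\noindent\underline{Step 3:}
We study the Kummer sheaf of $R$ on the hyperplane at infinity. Near most $s$ with a simple zero at one of these branch points, an explicit change of variables splits off a Kummer sheaf in one coordinate. Applying Artin's vanishing theorem once for each of $r$ branch points then saves a factor $q^{r/2}$, where $r$ is proportional to $k$ (\S\S\ref{sec product}, \ref{sec vanishing}).

\noindent\underline{Step 4:}
We write the character of $R$ as a quadratic Gauss sum. This bounds the number of Frobenius eigenvalues by $C^k$, with $C$ independent of $p$ (\S\ref{sec betti}).

Step 1 follows the pattern of \cite{Hel04}. Pellet's formula and the factorization of resultants over intersection points are used in Step 2 as in \cite{CCG08,SS22b}. Combining Artin's theorem with a local Kummer factor is the strategy of \cite{SS22b}, where the sheaf is a tensor product of pullbacks by linear forms. What is new in Step 3 is the decomposition for a discriminant, together with the iteration that makes up for its failure in codimension two.

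\subsection{Notation}
\begin{itemize}
\item $\mc O_v$, $\pi_v$, $\F_v$ are the integers, a uniformizer and the residue field of $K_v$. For finite $v$, we take $\pi_v$ to be the monic prime of $A$.
\item $F=\prod_DF_D$ is the factorization into irreducibles, and $F_\odd$ is the product of the $F_D$ with $a_D$ odd.
\item $G_{\mathrm{top}}$ is the part of highest weighted degree of $G\in A[x]$.
\item $\chi$ is the quadratic character and $\psi$ a nontrivial additive character of $\F_q$.
\item $\mc L_\chi(f)$ is the Kummer sheaf of a function $f$, extended by zero across $f=0$, and $\mc L_\psi$ is the Artin--Schreier sheaf.
\item Cohomology is taken over $\overline\F_q$, and $\Avg$ denotes an average over a finite set.
\end{itemize}

\section{Local Root Numbers}\label{sec local}

\subsection{Definition}
Let $x\in K_v^M$ with $F(x)\ne0$. Then $\eps_v(x)$ is Deligne's local constant \cite{Del73} of the Weil--Deligne representation attached to $\mc F_x$, formed with any additive character and the self-dual measure. Because of the alternating pairing, it equals $\pm1$ and does not depend on the character. It equals $1$ if $\mc F_x$ is unramified. The product formula \cite{Lau87} identifies $\prod_v\eps_v(x)$ with the sign in the functional equation.

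\subsection{Constancy on Discs}

\begin{lem}\label{lem disc}
Let $v$ be any place. Let $\xi\in K_v[y]^M$ satisfy $F(\xi(0))\neq0$ and
\[
F(\xi(y))\in F(\xi(0))\,(1+\pi_v\mc O_v[y]).
\]
Then $\eps_v(\xi(y))$ is constant for $y\in\mc O_v$.
\end{lem}

\begin{proof}
Let $\mc O_v\langle y\rangle$ be the $\pi_v$-adic completion of $\mc O_v[y]$ and let $T=\Spec\mc O_v\langle y\rangle[1/\pi_v]$. By hypothesis, $\xi$ defines a morphism $T\to U$.

Consider a Galois cover of $T$ whose degree $e$ is prime to $p$. After we adjoin $\pi_v^{1/e}$, it extends to an \'etale cover across the special fiber, by Abhyankar's lemma and purity \cite{SGA1}. It is then determined by its restriction to the special fiber. That fiber is an affine line, which has no nontrivial Galois covers of degree prime to $p$ over $\overline\F_q$. So the cover splits over a finite separable extension of $K_v$. Since $T$ is geometrically connected, the cover is pulled back from $K_v$. Thus $\xi^*\mc F$ is pulled back from $K_v$, and the representations $\mc F_{\xi(y)}$ are all isomorphic.
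\end{proof}

\subsection{Transversal Places}
Let $\Delta^\circ$ be the smooth locus of $\Delta$ over $\F_q$. Suppose that $v\nmid g$ is finite, $x\in\mc O_v^M$ and $v(F(x))=1$. Then the reduction $\bar x\in X(\F_v)$ lies in $\Delta^\circ$, and so on a unique component $D$.

\begin{prop}\label{prop transversal}
There is a class $\theta\in H^1_{\text{\rm\'et}}(\Delta^\circ,\mu_2)$, defined over $\F_q$, such that for all $v$ and $x$ as above,
\[
\eps_v(x)=(-1)^{a_D}\theta(\Frob_{\bar x}).
\]
\end{prop}

\begin{proof}
Let $\Spec B$ be an affine open subset of $D\cap\Delta^\circ$. By smoothness, the completion of $X$ along it has ring $B[[u]]$, with $u=F$. By Abhyankar's lemma, a Galois cover of $B((u))$ of degree $e$ prime to $p$ is dominated by $B'((u^{1/e}))$ for some finite \'etale $B'/B$. Hence the pullback of $\mc F$ to $B((u))$ comes from a lisse sheaf $\mc G$ on $\Spec B[u^{\pm1}]$ that is tame at $u=0$ and $u=\infty$. Its inertia invariants at $u=0$ form a lisse sheaf $\mc G^I$ on $\Spec B$, of corank $a_D$.

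For a point $z$ of $\Spec B$ over a finite field, let $\mc G_z$ be the corresponding sheaf on $\mathbb G_m$ and let $\eps(z)=\pm1$ be its root number at $0$. By Hensel's lemma, the pullback of $\mc F$ to any formal arc through $z$ on which $F$ is a uniformizer is isomorphic to the representation of $\mc G_z$ at $0$. So $\eps(z)$ is independent of all choices, and $\eps_v(x)=\eps(\bar x)$.

The sheaf $\mc G_z$ is tame and has geometrically trivial determinant. For such a sheaf, Laumon's cohomological formula for local constants \cite[\S3.5]{Lau87} reads
\[
\eps(z)=\det\bigl(-\Frob\mid H^1_c(\A^1,j_*\mc G_z\otimes\mc L_\psi)\bigr),\qquad j:\mathbb G_m\hookrightarrow\A^1 .
\]
The space on the right is the cokernel of the injection $\mc G^I_z\to H^1_c(\mathbb G_m,\mc G_z\otimes\mc L_\psi)$. The target has dimension equal to the rank of $\mc F$. It is the stalk of a lisse sheaf on $\Spec B$, because the Swan conductors do not depend on $z$ \cite{Lau81}. Therefore $(-1)^{a_D}\eps(z)$ is the trace function of a lisse sheaf of rank one. By Chebotarev's theorem this sheaf has order at most two, and the sheaves for different $B$ agree on overlaps.
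\end{proof}

We define $h_D$ to be the restriction of this $\theta$ to the generic point of $D$.

\subsection{Sieves}
Densities are taken with respect to the boxes $B(n)$. Each $\mc C(n)$ is a fixed positive proportion of $B(n)$ for large $n$.

\begin{lem}[{\cite[Lemmas 5.1 and 7.1]{Poo03}}]\label{lem sieve}
Let $G,G'\in A[x]$ be coprime in $K[x]$, with $G$ squarefree in $K[x]$. Consider the $x$ for which some prime of degree greater than $z$ divides $G(x)$ twice, or divides both $G(x)$ and $G'(x)$. Their upper density tends to $0$ as $z\to\infty$.
\end{lem}

\begin{lem}\label{lem small}
Let $G\in A[x]$ be nonzero of weighted degree $d_G$, and let $S$ be a finite set of finite places. Consider the $x\in B(n)$ with $\deg G(x)\le d_Gn-e$ or with $v(G(x))\ge e$ for some $v\in S$. Their upper density tends to $0$ as $e\to\infty$.
\end{lem}

\begin{proof}
After rescaling at $\infty$, the boxes equidistribute in $\prod_{v\in S\cup\{\infty\}}\mc O_v^M$. Moreover,
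\begin{equation}\label{eq top}
t^{-d_Gn}G(t^{w_1n}\xi_1,\dots,t^{w_Mn}\xi_M)\longrightarrow G_{\mathrm{top}}(\xi)
\end{equation}
coefficientwise in $K_\infty[\xi]$. Finally, the zero set of a nonzero polynomial is closed and has Haar measure zero.
\end{proof}

\section{A Character Sum Estimate}\label{sec sum}

\subsection{Statement}
Fix $k\ge1$, and let $V\cong\A^{k+1}$ be the space of polynomials $s(t)$ of degree at most $k$.

\begin{dfn}
Let $P=\sum_{j=0}^\delta p_j(t)y^j\in A[y]$ have degree $\delta\ge1$ in $y$, and put $N=\deg p_0$. Call $P$ \emph{admissible} if
\[
\deg p_j+jk<N\quad(1\le j\le\delta),\qquad N\le\delta k+k/2 .
\]
We also call $P=1$ admissible, with $\delta=N=0$ and all its discriminants equal to $1$.
\end{dfn}

If $P$ is admissible, then $P_s(t)=P(t,s(t))$ has degree $N$ and the same leading coefficient $c_0$ for all $s\in V(\overline\F_q)$. Let $E$ be a finite Galois-stable set of points $w=(t_w,y_w)$ of $\A^2(\overline\F_q)$. Define a polynomial on $V$ and a polynomial in $t$ by
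\begin{align*}
R(s)&=\Disc_t(P_s)\prod_{w\in E}(s(t_w)-y_w),\\
\mf d(t)&=p_\delta(t)^2\Disc_y(P)\prod_{w\in E}(t-t_w).
\end{align*}

\begin{thm}\label{thm sum}
Let $P$ be admissible and let $r$ be an integer with $1\le r\le k/(8\delta+8)$. If $\mf d$ has at least $r$ simple roots in $\overline\F_q$, then
\[
\Bigl|\Avg_{s\in V(\F_q)}\chi(R(s))\Bigr|\le3(2\delta+8)^{k+1+11N+3|E|}\,q^{-r/2}.
\]
\end{thm}

For the rest of this section, fix simple roots $t_1,\dots,t_r$ of $\mf d$.

\subsection{Local Structure at Infinity}\label{sec product}
We work over $\overline\F_q$. Embed $V$ in $\PP^{k+1}$ with homogeneous coordinates $(\lambda:s)$, and let $\mc K$ be the extension by zero of $\mc L_\chi(R)[k+1]$. Consider the flag of linear subspaces
\[
Y_{-1}=\PP^{k+1},\qquad Y_j=\{\lambda=s(t_1)=\dots=s(t_j)=0\}\quad(0\le j\le r),
\]
with inclusions $i_j:Y_j\to\PP^{k+1}$. For $s\neq0$, define the \emph{defect}
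\[
c(s)=k-\#\{\text{simple zeros of $s$ that are not roots of }\mf d\}.
\]

\begin{prop}\label{prop product}
Let $(0:s_0)\in Y_r$. Suppose that $c(s_0)\le4r$ and that some $t_j$ is a simple zero of $s_0$. Then $i_r^!\mc K$ vanishes near $(0:s_0)$.
\end{prop}

\begin{proof}
By smooth base change, we may work on the affine cone. Let $\mc O$ be the henselization of the cone at $(0,s_0)$, with maximal ideal $\mf m$. Put
\[
\mathbf P(t)=\sum_ip_i(t)\lambda^{\delta-i}s(t)^i\in\mc O[t].
\]
This has degree $N$ and leading coefficient $c_0\lambda^\delta$, and it reduces to $p_\delta s_0^\delta$ modulo $\mf m$. Up to a shift, $\mc K$ pulls back to $\mc L_\chi(f)$, where
\[
f=\lambda^{|E|+2}\Disc(\mathbf P)\prod_{w\in E}(s(t_w)-\lambda y_w).
\]
Let $T$ consist of $t_j$ and the simple zeros of $s_0$ that are not roots of $\mf d$. Note that $p_\delta$ does not vanish on $T$.

\noindent\underline{The roots near $T$:}
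Let $t_*\in T$, and lift it to a root $\tau\in\mc O$ of $s$. Then
\[
\mathbf P(\tau+\lambda z)=\lambda^\delta W(z),\qquad W\in\mc O[z],\qquad W\equiv P(\tau,s'(\tau)z)\pmod\lambda .
\]
The last polynomial has degree $\delta$ and unit leading coefficient. By Hensel's lemma, $W$ has a monic factor $W_*$ of degree $\delta$ that is congruent modulo $\lambda$ to a unit multiple of it. The polynomial
\[
Q_*(t)=\lambda^\delta W_*((t-\tau)/\lambda)\in\mc O[t]
\]
is monic and reduces to $(t-t_*)^\delta$. It divides $\mathbf P$ over $\mc O[1/\lambda]$, and hence over $\mc O$. Furthermore,
\begin{equation}\label{eq cluster}
\begin{gathered}
\Disc Q_*=\lambda^{\delta(\delta-1)}\Disc W_*,\\
\Disc W_*\equiv(\text{unit})\cdot\Disc_y(P)(\tau)\pmod\lambda.
\end{gathered}
\end{equation}
In particular, $\Disc W_*$ is a unit if $t_*\ne t_j$.

Since $t_j$ is a simple root of $\mf d$, exactly one of the following holds:
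\begin{itemize}
\item $\Disc_y(P)$ has a simple zero at $t_j$, and no point of $E$ lies over $t_j$. Put $u=\Disc W_*$ for $t_*=t_j$.
\item $\Disc_y(P)(t_j)\neq0$, and exactly one $w\in E$ lies over $t_j$. Put $u=s(t_j)-\lambda y_w$.
\end{itemize}
For $t_*=t_j$, the element $\tau-t_j$ is a unit multiple of $s(t_j)$. So in both cases
\begin{equation}\label{eq u}
u\equiv(\text{unit})\cdot s(t_j)\pmod\lambda .
\end{equation}
Thus $\lambda$ and $u$ are part of a regular system of parameters, and $u$ vanishes on $Y_r$.

\noindent\underline{The remaining roots:}
The $Q_*$ are pairwise comaximal, so $\mathbf P=Q\Phi$ with $Q=\prod_{t_*\in T}Q_*$ and $\Phi\in\mc O[t]$. The reduction of $\Phi$ does not vanish on $T$, so the resultant of $Q$ and $\Phi$ is a unit. Let $\Psi\in\overline\F_q[t]$ be the monic squarefree polynomial whose roots are the zeros of $s_0$ outside $T$. By \eqref{eq cluster} and the formula for the discriminant of a product,
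\begin{equation}\label{eq split}
f=(\text{unit})\cdot uf_1,\qquad f_1=\lambda^a\Disc(\Phi)\prod_{\substack{w\in E\\ \Psi(t_w)=0}}(s(t_w)-\lambda y_w)
\end{equation}
for some $a>0$. Since $|T|>k-4r$, we also have
\begin{equation}\label{eq room}
\deg(\Phi\Psi)\le(N-\delta|T|)+(k-|T|)\le k/2+4r(\delta+1)\le k .
\end{equation}

\noindent\underline{The change of variables:}
We now vary $u$ while keeping $f_1$ fixed. Let $\mc O'$ be the henselization of $(\mc O/u)[\omega]$ at $(\mf m,\omega)$, and keep the same names for elements of $\mc O$ and their images in $\mc O/u\subset\mc O'$. By \eqref{eq room}, the substitution
\[
(\lambda,s)\longmapsto(\lambda,\ s+\omega\Phi\Psi)
\]
defines a local homomorphism $\iota:\mc O\to\mc O'$.

Modulo $\omega$, this is the quotient map $\mc O\to\mc O/u$, so $\omega$ divides $\iota(u)$. Modulo $\mf m$, equation \eqref{eq u} shows that $\iota(u)$ is a unit times $\omega\Phi(t_j)\Psi(t_j)$. Hence $\iota(u)$ is a unit times $\omega$. It follows that $\iota$ is surjective on cotangent spaces. Both rings are henselizations of smooth varieties of dimension $k+2$ at closed points, so $\iota$ is an isomorphism.

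We claim that $\iota(\Phi)=\Phi$. Indeed, $\iota(\mathbf P)\equiv\mathbf P\pmod{\omega\Phi}$, so $\iota(\mathbf P)=Q_1\Phi$ with $Q_1\equiv Q\pmod\omega$. Both $\iota(\mathbf P)$ and $\Phi$ have leading coefficient $c_0\lambda^\delta$, which is nonzero in the domain $\mc O'$. So $Q_1$ is monic of the same degree as $Q$. The factorizations $Q_1\cdot\Phi$ and $\iota(Q)\cdot\iota(\Phi)$ lift the same coprime factorization over the residue field, and the uniqueness in Hensel's lemma gives the claim.

The map $\iota$ also fixes $\lambda$, and it fixes $s(t_w)$ whenever $\Psi(t_w)=0$. Thus \eqref{eq split} gives $\iota(f)=(\text{unit})\cdot\omega f_1$, with $f_1\in\mc O/u$.

\noindent\underline{Conclusion:}
Units of $\mc O'$ are squares. Hence, \'etale locally, our sheaf is $\mc L_\chi(\omega)\boxtimes\mc L_\chi(f_1)$ on the product of $\A^1$ with a smooth variety, and the divisor $u=0$ is $\omega=0$. The sheaf $\mc L_\chi(\omega)$ equals the derived direct image of its restriction to $\mathbb G_m$. By the K\"unneth formula \cite[Th.\ finitude]{Del77}, the product has the same property along $\omega=0$. Its exceptional inverse image on $u=0$ therefore vanishes, and this divisor contains $Y_r$.
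\end{proof}

\subsection{Vanishing of Cohomology}\label{sec vanishing}

\begin{prop}\label{prop vanishing}
$H^i_c(V,\mc L_\chi(R))=0$ for $i>2(k+1)-r$.
\end{prop}

\begin{proof}
Put $\mc K_j=i_j^!\mc K$. We first bound the support of $\mc K_r$ inside $Y_0\cong\PP^k$. The polynomials with a multiple zero at every $t_j$ form a subspace of dimension $k-2r$. A polynomial of defect $c$ has at most $(k-c)+c/2$ distinct zeros outside the finitely many roots of $\mf d$. So the locus $c(s)>4r$ also has dimension at most $k-2r$. By Proposition \ref{prop product}, the support of $\mc K_r$ has dimension at most $k-2r$.

We use three standard facts about a complex $\mc M\in{}^pD^{\le a}$ \cite[\S\S4.1--4.2]{BBD82}:
\begin{itemize}
\item on an affine variety, $H^i(\mc M)=0$ for $i>a$ (Artin's theorem);
\item the exceptional inverse image of $\mc M$ on a Cartier divisor lies in ${}^pD^{\le a+1}$;
\item $H^i(\mc M)=0$ for $i>a+\dim\operatorname{supp}\mc M$.
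\end{itemize}
Since $\mc K\in{}^pD^{\le0}$, we get $\mc K_j\in{}^pD^{\le j+1}$. For $0\le j\le r$, the variety $Y_{j-1}\setminus Y_j$ is affine. So in the exact sequence
\[
H^i(Y_j,\mc K_j)\to H^i(Y_{j-1},\mc K_{j-1})\to H^i(Y_{j-1}\setminus Y_j,\mc K_{j-1}),
\]
the last term vanishes for $i>j$. Hence $H^i(Y_r,\mc K_r)$ surjects onto $H^i(\PP^{k+1},\mc K)$ for $i>r$. The former vanishes for
\[
i>(r+1)+(k-2r)=k+1-r,
\]
and the latter is $H_c^{i+k+1}(V,\mc L_\chi(R))$.
\end{proof}

\subsection{Counting Eigenvalues}\label{sec betti}
We use the following consequence of \cite[Theorem 12]{Kat01}. Suppose that $J\subseteq\A^a$ is defined by $b$ equations of degree at most $e$, and that $\phi$ is a polynomial of degree at most $e$. Then
\begin{equation}\label{eq katz}
\sum_i\dim H^i_c(J,\mc L_\psi(\phi))\le3(2e+2)^{a+b}.
\end{equation}
The degree of $R$ grows with $k$, so we first lower it by adding variables.

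\begin{proof}[Proof of Theorem \ref{thm sum}]
Let $B$ be the \'etale $\F_q$-algebra of functions on $E$, and let $\beta_s\in B$ be the function $w\mapsto s(t_w)-y_w$. Consider tuples
\[
(s,\ u_0,u_1,u_2,u_3,u_4,\ b_0,b_1),
\]
where $s\in V$, $b_0,b_1\in B$, and the $u_i$ are polynomials in $t$ of degree less than $N$, except that $\deg u_3<2N$. Let $J$ be the variety of such tuples that satisfy
\[
u_1P_s'+u_2P_s=1,\qquad P_s'u_0^2=u_3P_s+u_4,\qquad b_1\beta_s=1 .
\]
If $P=1$, we omit the $u_i$ and the first two conditions. There are $k+1+6N+2|E|$ coordinates and at most $5N+|E|$ equations, each of degree at most $\delta+2$. The points of $J$ correspond bijectively to the triples $(s,u_0,b_0)$ with $R(s)\ne0$. Define a function of degree at most $3$ by
\[
\phi=c_0^{-1}(\text{coefficient of $t^{N-1}$ in }u_4)+\operatorname{Tr}_B(\beta_sb_0^2).
\]

By Lagrange interpolation, the first term is the trace of $u_0^2$ on the algebra of polynomials modulo $P_s$. For fixed $s$, the function $\phi$ is therefore a quadratic form in $(u_0,b_0)$. Its determinant is $c_1R(s)$ for a constant $c_1\in\F_q^\times$.

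Let $\Sigma_\nu$ be the sum of the quadratic character of $R$ over $V(\F_{q^\nu})$, and let $\mf g$ be the quadratic Gauss sum of $\F_q$. Summing over $(u_0,b_0)$ and using the Hasse--Davenport relation gives
\[
\sum_{J(\F_{q^\nu})}\psi(\operatorname{Tr}_{\F_{q^\nu}/\F_q}\phi)=\chi(c_1)^\nu\bigl(-(-\mf g)^\nu\bigr)^{N+|E|}\,\Sigma_\nu .
\]
Apply the trace formula on $J$, and \eqref{eq katz} with $e=\delta+3$. This yields distinct nonzero $\alpha_i$ and nonzero integers $n_i$ such that
\[
\Sigma_\nu=\sum_in_i\alpha_i^\nu\quad\text{for all }\nu\ge1,\qquad\sum_i|n_i|\le3(2\delta+8)^{k+1+11N+3|E|}.
\]
Such an expression for $\Sigma_\nu$ is unique. By the trace formula on $V$, each $\alpha_i$ is thus a Frobenius eigenvalue on $H^*_c(V,\mc L_\chi(R))$. Proposition \ref{prop vanishing} and Deligne's bound on weights \cite{Del80} give $|\alpha_i|\le q^{k+1-r/2}$. Now take $\nu=1$.
\end{proof}

\section{Test Curves}\label{sec curves}
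In this section we assume condition (2) of Theorem \ref{mainthm}, and treat two cases in parallel:
\begin{itemize}
\item the \emph{odd case}, where $F_\odd\neq1$;
\item the \emph{residual case}, where $F_\odd=1$ and $\rho(\mc F)\ne0$.
\end{itemize}
Replacing $g$ by a multiple changes no root number, and we do so freely.

\subsection{Choice of the Curve}
Choose $H\in A[x]$ that is coprime to $F$, represents $h_D$ on every $D$, and vanishes on $\Delta\setminus\Delta^\circ$. For example, take $H=H_0^2\sum_D(F/F_D)^2H_D$, where $H_D$ represents $h_D$, and $H_0$ vanishes on $\Delta\setminus\Delta^\circ$ but on no $D$.

Let $Z\subset X$ be the reduced subscheme $F=H=0$. It has pure codimension two or is empty, and we may assume that its components dominate the $t$-line. On $\Delta\setminus Z$, the class $\theta$ is the Kummer class of $H$. The intersection cycle of $F$ and $H$ is congruent to $\rho(\mc F)$ modulo $2$. In the residual case, fix a component $Z_1$ of $Z$ that has odd multiplicity in this cycle.

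Let $\Gamma$ be the affine space over $K$ of curves $\gamma=(\gamma_1,\dots,\gamma_M)$ with $\gamma_i\in y^2K[y]$ of degree at most $3w_i$. We consider $\gamma$ with coefficients in $A$ for which $F(x+\gamma(y))$ has degree exactly $3d$ in $y$. This is a nonempty open condition. The leading coefficient lies in $A$, and we invert it. The map
\[
\sigma:Z\times\A^1\to X,\qquad((t,z),y)\mapsto(t,z-\gamma(y))
\]
is then finite, so its image is a proper closed subset.

\begin{lem}\label{lem curve}
There are such a $\gamma$ and coprime $G,G'\in A[x]$, with $G$ irreducible of positive degree in $x$, for which the following holds over the open set $G'\neq0$:
\begin{itemize}
\item In the odd case, $\Disc_yF_\odd(x+\gamma(y))$ is a unit times $G$, and the image of $\sigma$ is empty.
\item In the residual case, $\sigma$ is an isomorphism onto $G=0$, and its source involves only smooth points of $Z$ that lie on $Z_1$.
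\end{itemize}
\end{lem}

\begin{proof}
The curves with coefficients in $A$ are Zariski dense in $\Gamma$ over any extension of $K$. It is therefore enough to check that the conditions imposed below hold for general $\gamma$.

\noindent\underline{Odd case:}
Take $G=F_D$ with $a_D$ odd, and let $\xi$ be the generic point of $D$. Since $F$ is squarefree over $\overline K$, its gradient in $x$ does not vanish at $\xi$. So for general $\gamma$, the polynomial $F(\xi+\gamma(y))$ has a zero of order exactly two at $y=0$.

For each $y\ne0$, the linear map $\gamma\mapsto(\gamma(y),\gamma'(y))$ is surjective, because we may use $y^2$ and $y^3$ in every coordinate. The pairs $(z,z')$ with $z\in Z$, or with $F(z)=\nabla F(z)\cdot z'=0$, have codimension at least two. As $y$ has only one degree of freedom, a general $\gamma$ avoids them for all $y\neq 0$. That is, the curve $\xi+\gamma(y)$ misses $Z$, and all other zeros of $F(\xi+\gamma(y))$ are simple.

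In particular, $\xi$ is not in the image of $\sigma$. Over the henselian local ring at $\xi$, the polynomial $F_\odd(x+\gamma(y))$ has a factor $y^2+by+c$ that reduces to $y^2$. The cofactor has separable reduction, not vanishing at $0$. Setting $y=0$ shows that $c$ is a uniformizer, and hence so is $b^2-4c$. Thus $G$ divides the discriminant exactly once. Let $G'$ be the product of the complementary factor and a polynomial that vanishes on the image of $\sigma$ but not at $\xi$.

\noindent\underline{Residual case:}
Let $\zeta$ be the generic point of $Z_1$. For each $y\ne1$, the linear map $\gamma\mapsto\gamma(y)-\gamma(1)$ is surjective. So for general $\gamma$, the curve $\zeta+\gamma(y)-\gamma(1)$ meets $Z$ only at $y=1$. At $\zeta$, the scheme $Z$ is smooth of dimension $M-1$ over $\F_q$. Hence a general vector $\gamma'(1)$ is not tangent to it.

The fiber of $\sigma$ over $\sigma(\zeta,1)$ is then a single reduced point. As $\sigma$ is finite, it is a closed immersion over a neighborhood of this point. Let $G$ define the hypersurface $\sigma(Z_1\times\A^1)$. Let $G'\neq0$ be a smaller neighborhood that avoids the images of the singular locus of $Z$ and of its other components.
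\end{proof}

\subsection{Root Numbers Along the Curve}
Fix $\gamma,G,G'$ as in Lemma \ref{lem curve}. Let $S$ be a finite set of finite places containing those that divide $g$. Let $e\ge1$ and $m=\prod_{v\in S}\pi_v^e$.

\begin{dfn}
Call $x\in B(n)$ \emph{transversal} if no prime outside $S$ divides $F(x)$ twice, or divides both $F(x)$ and $H(x)$. Call $x$ \emph{regular} if:
\begin{enumerate}
\item $v(F(x)G(x))<e$ for all $v\in S$;
\item $\deg F(x)>dn-e$ and $\deg G(x)>n-e$;
\item the $K$-point $x$ is not in the image of $\sigma$;
\item no prime outside $S$ divides $G(x)$ twice, or divides both $G(x)$ and $G'(x)$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop along}
Fix a sufficiently large integer $\kappa$. Let $n$ be large and put $k=\lfloor n/3\rfloor-\kappa$. For every regular $x\in B(n)$, there are a sign $c_x$ and a pair $(P,E)$ as in \S\ref{sec sum} such that:
\begin{enumerate}
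\item $P$ is admissible, $\delta\le3d$ and $|E|\le20d^2k$;
\item $\mf d$ has at least $k$ simple roots;
\item for all $s\in V(\F_q)$ such that $x+\gamma(ms)$ is transversal,
\[
\eps(x+\gamma(ms))=c_x\,\chi(R(s)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $\varphi(t,y)=(t,x+\gamma(my))$. The terms $O(1)$ below do not depend on $x$, $n$ or $\kappa$.

\noindent\underline{Definition of $P$:}
Let $f_D$ be the part of $F_D(x)$ supported on $S$. Since $F_D\circ\varphi\equiv F_D(x)\pmod m$, the quotient $P_D=(F_D\circ\varphi)/f_D$ lies in $A[y]$. It is a nonzero constant modulo each $v\in S$. Put
\[
P=\prod_{a_D\text{ odd}}P_D,\qquad P^\sharp=\prod_DP_D .
\]
Let $d_D$ be the weighted degree of $F_D$. Regularity gives $\deg F_D(x)=d_Dn+O(1)$. The coefficient of $y^j$ in $F_D(x+\gamma(y))$ has weighted degree at most $d_D-j/3$ in $x$. Hence the coefficient of $y^j$ in $F_D\circ\varphi$ has degree at most
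\[
d_Dn-jk-j\kappa+O(1)
\]
in $t$. For large $\kappa$, each $P_D$ thus satisfies the first condition of admissibility, and so do $P$ and $P^\sharp$. Also $\delta=3\sum_{a_D\text{ odd}}d_D$ and $N=\delta n/3+O(1)$. So $P$ is admissible for large $n$.

\noindent\underline{Definition of $E$:}
The plane curve $C=\{P^\sharp=0\}$ has no points over $S$, and it is finite over the rest of the affine $t$-line. By condition (3) of regularity, the set $E^\sharp$ of its points at which $H\circ\varphi$ vanishes is finite. For $w\in E^\sharp$, let $i_w$ be the intersection multiplicity of $P^\sharp$ and $H\circ\varphi$ at $w$. Put
\[
E=\{w\in E^\sharp:i_w\text{ is odd}\}.
\]

Since $\theta$ is defined on all of $\Delta^\circ$, the function $H$ is a unit times a square in every local ring of $\Delta^\circ$. So $i_w$ is even if $\varphi(w)\in\Delta^\circ$. The points of $E$ are therefore common zeros of the pullbacks of $F$ and its first partial derivatives. They are isolated, because $\Delta\setminus\Delta^\circ\subseteq Z$. These pullbacks have degree at most $3d$ in $y$ and at most $dn+O(1)$ in $t$. B\'ezout's theorem on $\PP^1\times\PP^1$ gives $|E|\le6d^2n+O(1)$, which proves (1).

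\noindent\underline{Simple roots:}
The polynomial $G(x)$ has at least $n-O(1)$ roots $t_0$ outside $S$. Each is simple, and $G'(x)$ does not vanish at it. We check that $t_0$ is a simple root of $\mf d$.

In the odd case, $\Disc_y(P)$ equals $\Disc_yF_\odd(x+\gamma(y))$ up to an $S$-unit, and $p_\delta$ is an $S$-unit. By Lemma \ref{lem curve}, $\Disc_y(P)$ has a simple zero at $t_0$, and no point of $E^\sharp$ lies over $t_0$.

In the residual case $P=1$. Away from $S$, the scheme $\varphi^{-1}(Z)$ is the fiber product of $\sigma$ with the section $t\mapsto(t,x(t))$. By Lemma \ref{lem curve}, its part over $t_0$ is isomorphic to that of $G(x(t))=0$, so it is a single reduced point $w$. Thus $\varphi$ meets $Z$ transversally at a smooth point on $Z_1$. Pullback commutes with intersection products \cite[Ch.~8]{Ful98}, so $i_w$ is the multiplicity of $Z_1$ in the intersection of $F$ and $H$. This is odd, so $w\in E$. This proves (2).

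\noindent\underline{The root number:}
Let $x'=x+\gamma(ms)$. Lemma \ref{lem disc} applies to $x+\gamma(my)$ at each $v\in S$. By the degree estimate above, it also applies to $x+\gamma(mt^ky)$ at $\infty$. Hence $\eps_v(x')=\eps_v(x)$ for $v\in S\cup\{\infty\}$.

Let $\Nm(s)$ be the determinant of multiplication by $H(x')$ on the algebra of polynomials modulo $P^\sharp_s$. Since $P^\sharp_s$ has constant degree and leading coefficient, $\Nm$ is a polynomial function on $V$. If $x'$ is transversal, then $\Nm(s)\neq0$, and Proposition \ref{prop transversal} gives
\[
\prod_{v\notin S\cup\{\infty\}}\eps_v(x')=\mu(P_s)\prod_{\pi_v\mid P^\sharp_s}\left(\frac{H(x')}v\right)=\mu(P_s)\,\chi(\Nm(s)).
\]
Pellet's formula states that $\mu(P_s)=(-1)^N\chi(\Disc P_s)$.

It remains to factor $\Nm$. Let $I\subset V\times\A^1$ be the preimage of $C$ under the smooth map $(s,t)\mapsto(t,s(t))$. It is finite and flat over $V$, and $\dv(\Nm)$ is the pushforward of the divisor of $H\circ\varphi$ on $I$. That divisor is the sum of the fibers over the points $w\in E^\sharp$, with multiplicities $i_w$. The fiber over $w$ maps isomorphically onto the hyperplane $s(t_w)=y_w$. Hence
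\[
\Nm(s)=c\prod_{w\in E^\sharp}(s(t_w)-y_w)^{i_w},\qquad c\in\F_q^\times.
\]
The $i_w$ are Galois invariant, so removing the even parts of the exponents changes this by a square in $\F_q^\times$. This proves (3).
\end{proof}

\section{Final Result}

\subsection{Equidistribution}

\begin{proof}[Proof that \textup{(2)} implies \textup{(1)} in Theorem \ref{mainthm}]
Fix a cell $\mc C$ and $\eta>0$. By Lemmas \ref{lem sieve} and \ref{lem small}, we can choose first $S$ and then $e$ so that, for large $n$, all but a proportion $\eta$ of $\mc C(n)$ is both regular and transversal. We take them large enough that translation by $mA^M$ preserves $\mc C_v$ for every finite $v$.

For $s\in V(\F_q)$, we have $\deg\gamma_i(ms)\le w_in-3\kappa+O(1)$. So for large $\kappa$, translation by $\gamma(ms)$ permutes $\mc C(n)$. Therefore
\[
\Avg_{x\in\mc C(n)}\eps(x)=\Avg_{x\in\mc C(n)}\ \Avg_{s\in V(\F_q)}\eps(x+\gamma(ms)).
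\]
The $x$ that are not regular contribute at most $\eta$. For the others, replace the summand by $c_x\chi(R(s))$, using Proposition \ref{prop along}. For each fixed $s$, the translate $x+\gamma(ms)$ is transversal outside a proportion $\eta$ of $\mc C(n)$. So this replacement costs at most $2\eta$.

Now apply Theorem \ref{thm sum} with $r=\lfloor k/(32d)\rfloor$. We have $N\le4dk$ and $|E|\le20d^2k$, so $k+1+11N+3|E|\le106d^2k$. Hence
\[
\Bigl|\Avg_{x\in\mc C(n)}\eps(x)\Bigr|\le3\eta+3q^{1/2}\left((6d+8)^{106d^2}q^{-1/(64d)}\right)^k .
\]
Since $106\cdot64<7000$, the last term tends to zero for $q\ge q_0(d)$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{The Remaining Families}
Let $\alpha=\sum_i\{f_i,g_i\}\in K_2(K(x))/2$, with nonzero $f_i,g_i\in A[x]$. Away from the zeros of the $f_i$ and $g_i$, write $\alpha_v(x)=\prod_i(f_i(x),g_i(x))_v$ for the product of Hilbert symbols. The next theorem completes the proof of Theorem \ref{mainthm}.

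\begin{thm}\label{thm euler}
Let $q$ be any odd prime power. Suppose that all $a_D$ are even and that $\rho(\mc F)=0$. Then there is $\alpha\in K_2(K(x))/2$ such that, for every cell $\mc C$,
\[
\Avg_{x\in\mc C(n)}\eps(x)=c_\infty(n)\prod_{v\ne\infty}c_v+o(1).
\]
Here $c_v$ is the mean of $\eps_v\alpha_v$ over $\mc C_v$, and $c_\infty(n)$ is the mean of $\eps_\infty\alpha_\infty$ over $\{(t^{w_in}\xi_i)_i:\xi\in\mc C_\infty\}$. The product converges absolutely. For some cell, the average has absolute value greater than $1/2$ for all large $n$.
\end{thm}

\begin{proof}
By homotopy invariance for cycle modules \cite[Prop.~8.6]{Ros96}, the sequence
\[
K_2(K(x))/2\longrightarrow\bigoplus_{\operatorname{codim}D=1}K(D)^\times/2\xrightarrow{\ \dv\ }\bigoplus_{\operatorname{codim}Z=2}\Z/2
\]
on $\A^M_K$ is exact. So there is an $\alpha$ whose tame symbol is $h_D$ along each component of $\Delta$, and is trivial along every other divisor. Let $\widetilde F$ be the product of the distinct irreducible factors of $F\prod_if_ig_i$ that involve $x$. Let $S$ be a finite set of finite places containing those that divide $g$ or the content of some $f_i$ or $g_i$.

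We claim that $\eps_v(x)=\alpha_v(x)$ if $v\notin S$ is finite, $x\in\mc O_v^M$ and $v(\widetilde F(x))\le1$. If the valuation is $0$, both sides are $1$. If it is $1$, then $x$ meets a single component of $\widetilde F=0$, and does so transversally. In that case $\alpha_v(x)$ is the quadratic character of the tame symbol of $\alpha$ along this component, evaluated at $\bar x$. The claim then follows from Proposition \ref{prop transversal}. By Hilbert reciprocity,
\begin{equation}\label{eq finite}
\eps(x)=\prod_{v\in S\cup\{\infty\}}\eps_v(x)\alpha_v(x)
\end{equation}
whenever $\widetilde F(x)$ is squarefree outside $S$.

By Lemma \ref{lem sieve}, the upper density of the exceptions tends to zero as $S$ grows. By the Chinese remainder theorem, this forces the measures of the sets $v(\widetilde F(x))\geq2$ to be summable over $v$. Thus $\sum_v|1-c_v|<\infty$.

Lemma \ref{lem disc}, applied to lines, shows that $\eps_v$ is locally constant on $\widetilde F\ne0$. The same is true of $\alpha_v$, since principal units are squares. At $\infty$ this is uniform in $n$, by \eqref{eq top}: each $\xi$ with $\widetilde F_{\mathrm{top}}(\xi)\neq0$ has a neighborhood on which the rescaled function $\eps_\infty\alpha_\infty$ is constant for every large $n$. The excluded sets are closed and have measure zero. So the average of the right side of \eqref{eq finite} is $c_\infty(n)\prod_{v\in S}c_v+o(1)$. Letting $S$ grow gives the formula.

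For the last assertion, take $S$ so large that the product of the means over $\mc O_v^M$ for finite $v\notin S$ exceeds $3/4$. At the places of $S\cup\{\infty\}$, choose balls on which the functions are constant.
\end{proof}

\subsection{The Corollaries}

\begin{proof}[Proof of Corollary \ref{cor abelian}]
The abelian scheme and a polarization extend over $U$ for a suitable $g$. If $\ell$ is a primitive root modulo $p$, then its rational $\ell$-adic Tate module is a symplectic family. The conductor $a_D$ is the toric rank plus twice the unipotent rank of the reduction along $D$ \cite[Exp.~IX]{SGA7}. So Theorem \ref{mainthm} applies. The root number gives the parity of the analytic rank. By Trihan and Yasuda \cite{TY14}, this is also the parity of the Selmer corank at every prime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor examples}]
Let $F$ be the reduced equation of the locus of singular members. It is defined over $\F_p$, so it is squarefree over $\overline K$, and its weighted degree is bounded independently of $p$.

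In the first family, a general singular member is an irreducible curve with one node. The toric rank is therefore $1$. The boxes with $w_i=2i$ and non-integral bound on the height are finite unions of sets $\mc C(n)$, so they are covered as well.

In the second family, a general singular member has one ordinary double point. By the Picard--Lefschetz formula, inertia acts on the middle cohomology by transvections in a vanishing cycle. The vanishing cycles are conjugate and span this cohomology \cite[Exp.~XVIII]{SGA7}, which is nonzero in degree at least $3$. Hence the vanishing cycle is nonzero.

In both families $a_D=1$, and Theorem \ref{mainthm} applies.
\end{proof}

\end{document}
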